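\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\CO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\CS}{\mathcal S}
\newcommand{\CC}{\mathcal C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
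\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Cycles of small degree]{Rational Equivalence of Cycles of Small Degree on Generic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectures of Bloch--Beilinson and Nori on the Chow groups of a very general hypersurface of degree $d$ in $\PP^{n+1}$ for all cycles whose support has degree at most $\varepsilon_n d^3$. We also prove a Mordell--Lang theorem for its zero-cycles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are complex. Cycles, Chow groups and singular cohomology have rational coefficients unless we say otherwise. Our starting point is the theorem below. Its first part is due to Voisin for $d\ge 2n+3$ \cite{Voi94,Voi96} and to Chen, Lewis and Sheng for $d=2n+2$ \cite{CLS21}. The second is due to Fakhruddin \cite{Fak02}.

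\begin{thm}[Voisin, Chen--Lewis--Sheng, Fakhruddin]\label{known}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d$, with $n\ge2$.
\begin{itemize}
\item If $d\ge 2n+2$, the map $X\to\CH_0(X)$ is injective.
\item If $d$ exceeds a certain linear function of $m$, any $m$ distinct points of $X$ are linearly independent in $\CH_0(X)$.
\end{itemize}
\end{thm}

Thus there are no short relations between points. Relations do appear once $2d$ points are allowed, because any two lines cut out equivalent cycles. From about $d^2/2$ points on, the Jacobians of the plane sections contribute infinitely many new kinds. Our aim is to determine the relations in a range that goes well past both thresholds.

Call $X$ \emph{generic} if it has an equation whose coefficients are algebraically independent over $\BQ$. A very general hypersurface is generic. Theorem \ref{known} is proved with the infinitesimal invariant
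\[
\delta:\CH_0(X)\longrightarrow H^n(X,\Omega^n_{X/\BQ}),
\]
which we recall in \S\ref{spreads}. One expects that it accounts for everything:

\begin{conj}[Bloch--Beilinson, Nori]\label{conj}
Let $X\subset\PP^{n+1}$ be a generic hypersurface of sufficiently large degree.
\begin{enumerate}
\item The map $\delta$ is injective.
\item For $w>0$, the group $\CH_w(X)$ is spanned by a linear section.
\end{enumerate}
\end{conj}

Part (1) is what the Bloch--Beilinson conjecture, in the form given in \cite{Lew01}, predicts in view of Nori's connectivity theorem. On special varieties $\delta$ need not be injective, even on the Albanese kernel \cite{Asa00}. Part (2) is from \cite[\S7]{Nor93}, and for $n=3$ it goes back to Griffiths and Harris \cite{GH85}.

For a cycle $z$, let $|z|$ be its support and $\deg|z|$ the sum of the degrees of its components, counted without multiplicities. For a zero-cycle this is the number of points. Our main theorem proves both parts of the conjecture for $\deg|z|\le\varepsilon_n d^3$, where $\varepsilon_n>0$ depends only on $n$. The coefficients of $z$ are unrestricted.

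\begin{thm}\label{main}
Let $X\subset\PP^{n+1}$ be a generic hypersurface of degree $d$, with $n\ge2$, and let $s\ge1$ be an integer such that
\begin{equation}\label{sbound}
d\ge 2n+2+(n+1)^2s.
\end{equation}
Let $z$ be a $w$-cycle on $X$ with $\deg|z|<\binom{s+w+3}{3}\big/\binom{w+3}{3}$.
\begin{enumerate}
\item If $w=0$, then $z$ is rationally equivalent to zero if and only if $\delta z=0$.
\item If $w>0$, then $z$ is rationally equivalent to a multiple of a linear section.
\end{enumerate}
\end{thm}

We deduce this from a statement that also says where the equivalence takes place.

\begin{thm}\label{precise}
Let $X\subset\PP^{n+1}$ be a generic hypersurface of degree $d$ and let $1\le c\le n$. Let $S\subset\PP^{n+1}$ be a closed subset of codimension at least $c-1$ which is the zero set of forms whose degrees add up to $e$. Assume that
\[
d\ge(c+1)(e+2).
\]
Let $z$ be a cycle of codimension $c$ on $X$ supported on $S$. If $c=n$, assume that $\delta z=0$. Then there is a cycle $V$ of dimension $n+1-c$ on $S$ such that
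\[
z=V\cdot X\quad\text{in }\CH_{n-c}(S\cap X).
\]
\end{thm}

Here $S$ may be reducible, arbitrarily singular and tangent to $X$. For $c=2$ it can be any hypersurface of degree at most $d/3-2$. So on a generic surface of degree $d\ge 9$ the theorem covers all zero-cycles with fewer than $\binom{\lfloor d/3\rfloor+1}{3}\sim p_g(X)/27$ points. It also shows that for \emph{every} smooth plane section $C$ of this surface, only torsion points of the Jacobian of $C$ become trivial in $\CH_0(X)$. For a general plane section this is due to Voisin \cite{Voi94}.

When the number of points is at most quadratic in $d$, the answer is an equality of cycles.

\begin{cor}\label{quadratic}
Let $X$ and $s$ be as in Theorem \ref{main}, and let $z$ be a zero-cycle supported on $m<\binom{s+2}{2}$ points. Then $z$ is rationally equivalent to zero if and only if $z=V\cdot X$ as cycles, where $V$ is a $1$-cycle of degree $0$ on $\PP^{n+1}$ that has no component in $X$ and satisfies $\deg|V|\le 2m/s$.
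\end{cor}

In this range the relations fall into finitely many types. The exponent $2$ is optimal for that; see Remark \ref{optimal}.

Our second result strengthens the injectivity of $X\to\CH_0(X)$ to a uniform theorem of Mordell--Lang type.

\begin{thm}\label{ML}
Let $X\subset\PP^{n+1}$ be a generic hypersurface of degree $d\ge 2n+2+(n+2)s$, with $s\ge1$. Let $\Lambda\subset\CH_0(X)$ be a subspace of finite dimension $r\ge1$. Among the sets of $m\ge1$ points of $X$ that impose independent conditions on forms of degree $s-1$, at most $(m+1)^{r-1}$ are the support of a cycle whose class lies in $\Lambda$.

In particular, if $d\ge3n+4$, at most $2^{r-1}$ points of $X$ have their class in $\Lambda$.
\end{thm}

It follows that the effective cycles with class in $\Lambda$ are not Zariski dense in $\Sym^mX$ for $1\le m\le\binom{n+s}{n+1}$. For the largest allowed $s$, this bound is asymptotically a fixed fraction of $p_g(X)$.

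The tool behind these results is an extension of Nori's connectivity theorem \cite{Nor93} to the pair $(\PP^{n+1}\setminus S,\,X\setminus S)$, where $S$ varies with $X$ in an arbitrary way (Theorem \ref{connectivity}). Asakura and Saito proved such a theorem when the boundary has normal crossings \cite{AS06}. We have no control over the singularities of $S$, and we cannot freeze $S$ either. That would confine $X$ to a family whose codimension may be of order $d^{n+1}$, far outside the range where Nori's theorem holds \cite{Otw04}. Instead we combine Nori's argument with a relative form of the theorem of Deligne and Dimca on the order of poles \cite{DD90}, which sees only the degrees of the equations of $S$. The method also applies to complete intersections in any smooth projective variety; see \S\ref{CI}.

The earlier results known to us concern cycles of much smaller degree. Riedl and Yang \cite{RY22}, and Bastianelli and Pacienza \cite{BP26}, study the set of points equivalent to a given one. Huang, Kadets and Martin show that if $d\ge4n+3$ and $p_1+\dots+p_d$ is equivalent to a linear section, then $d-2n$ of the $p_i$ are collinear \cite{HKM25}. They also describe, for $d\gg k,n$, the effective cycles of degree $kd$ defined over the function field of the space of hypersurfaces. In positive dimension, Wu treated curves of degree at most $2d-2$ on threefolds \cite{Wu90}, and N.~Chen and Yang proved that subvarieties of degree at most $kd$ are intersections with $X$ when $d\gg k,n$ \cite{CY25}.

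We do not prove Conjecture \ref{conj} for cycles of arbitrary degree. Beyond the order $d^3$, we can no longer arrange that $z$ is a divisor on $S\cap X$, and our argument would need the Hodge and Bloch--Beilinson conjectures in codimension at least two.

\section{Cycle classes of spreads}\label{spreads}

Put $P=\PP^{n+1}$ and $R_t=H^0(P,\CO(t))$.

\begin{defn}
A family of hypersurfaces $\X\subset\Y=P\times B$ is \emph{complete} if $B$ is an irreducible affine variety and the family is induced by a smooth morphism from $B$ to the open subset of $R_d$ of equations of smooth hypersurfaces.
\end{defn}

Suppose we are given a generic $X$ together with finitely many subvarieties, forms and rational equivalences. They are all defined over a finitely generated $\ol\BQ$-algebra $A\subset\BC$ containing the coefficients of $X$. Since these coefficients are algebraically independent, $\Spec A$ dominates the space of forms of degree $d$. After localizing $A$, this map is smooth and the given subvarieties extend to flat families. We obtain a complete family over $B=\Spec(A\otimes_{\ol\BQ}\BC)$. The inclusion $A\subset\BC$ defines a point $o\in B$, over which we recover the original data. We call this a \emph{spread}.

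A zero-cycle $z$ on $X$ spreads to a cycle $\Z$ of codimension $n$ on $\X$. Its class $\delta\Z\in H^n(\X,\Omega^n_\X)$ is defined on the model $\X_A$ over $\ol\BQ$. By definition, $\delta z$ is the image of this class in
\[
H^n(X,\Omega^n_{X/\BQ})=\varinjlim_A H^n(\X_A,\Omega^n_{\X_A/\ol\BQ}).
\]
It depends only on the rational equivalence class of $z$. If $\delta z=0$, then $\deg z=0$, and $\delta\Z=0$ for all sufficiently large $A$.

Write $\Z=\sum a_i\sigma_i(B)$ with sections $\sigma_i$, and let $N=\dim B$. On the generic fiber, Serre duality identifies $\delta\Z$ with the functional
\begin{equation}\label{trace}
\omega\longmapsto\sum a_i\,\sigma_i^*\omega
\end{equation}
on sections of $\Omega^N_\X$; see \cite[proof of Theorem 1]{Fak02}. This is the invariant used in \cite[\S2]{CLS21}.

We also need relative cohomology. Let $\Y$ be any smooth quasi-projective variety and $\X\subset\Y$ a closed subset. For $\CU\subset\Y$ open, we abbreviate $H^i(\CU,\CU\cap\X)$ to $H^i(\CU,\X)$. This group carries a mixed Hodge structure \cite{Del}. If $\X$ is smooth, the exact sequence of the pair shows that
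\begin{equation}\label{weights}
H^i(\CU,\X)\text{ has weights}\ \ge i-1.
\end{equation}
In that case, for a cycle $\Z$ of codimension $c$ on $\X$, we let
\[
\gamma(\Z)\in H^{2c+1}(\Y,\X)
\]
be the coboundary of its class in $H^{2c}(\X)$. It lies in $F^c$.

If $\X$ is a divisor with simple normal crossings, then $H^i(\CU,\X;\BC)$ is the hypercohomology on $\CU$ of the complex
\[
\CK^\bullet=\Omega^\bullet_\Y(\log\X)(-\X).
\]
Choose a smooth compactification $\ol\CU$ with boundary $D$ such that $D+\ol\X$ has simple normal crossings, where $\ol\X$ is the closure of $\CU\cap\X$. Then
\begin{equation}\label{hodge}
F^aH^i(\CU,\X;\BC)=\HH^i(\ol\CU,\CL^{\ge a}),\qquad
\CL^p=\Omega^p_{\ol\CU}\big(\log(D+\ol\X)\big)(-\ol\X).
\end{equation}
Taking $\CU=\Y$ and restricting from the compactification to $\Y$, we get a map
\[
\tau_0:F^aH^i(\Y,\X;\BC)\longrightarrow\HH^i(\Y,\CK^{\ge a}).
\]

For a complete family, we compose $\tau_0$ with the projection $\CK^{\ge n}\to\CK^n[-n]$ and obtain
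\[
\ol\delta:F^nH^{2n+1}(\Y,\X;\BC)\longrightarrow H^{n+1}(\Y,\CK^n).
\]
Let $\beta$ be the coboundary of the sequence $0\to\CK^n\to\Omega^n_\Y\to\Omega^n_\X\to0$. For $\Z$ of codimension $n$, the class of $\Z$ in $\HH^{2n}(\X,\Omega_\X^{\ge n})$ projects to $\delta\Z$. Hence, up to a nonzero constant,
\begin{equation}\label{compat}
\ol\delta\,\gamma(\Z)=\beta(\delta\Z).
\end{equation}

\section{Connectivity of the complement of a subvariety}

Except in Lemma \ref{pole}, $\X\subset\Y=P\times B$ denotes a complete family of hypersurfaces of degree $d$.

\subsection{Cohomology of $\CK^p(t)$}

We begin with a twisted form of the vanishing that underlies the effective versions of Nori's theorem; compare \cite{Par94}.

\begin{lem}\label{vanishing}
Suppose that $q\le n$ and $p+q+t<d$. Then $H^q(\CK^p(t)|_{P\times b})=0$ for all $b\in B$. Consequently $H^q(\Y,\CK^p(t))=0$, in both the Zariski and the analytic topology.
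\end{lem}

\begin{proof}
Let $E$ be the restriction of $T_\Y(-\log\X)$ to $P\times b$. It is the kernel of the map $T_P\oplus(T_bB\otimes\CO_P)\to\CO_{\X_b}(d)$. Since $T_bB\to R_d$ is onto, there is an exact sequence
\begin{equation}\label{E}
0\longrightarrow M_d\oplus\CO_P^{\oplus l}\longrightarrow E\longrightarrow T_P\longrightarrow0
\end{equation}
for some $l$, where $M_d=\ker(R_d\otimes\CO_P\to\CO_P(d))$. The bundles $M_d$, $\CO_P$ and $T_P$ are $1$-regular in the sense of Castelnuovo and Mumford, and hence so is $E$. Regularity is subadditive under tensor product with a vector bundle \cite[Proposition 1.8.9]{Laz04}, so $\wedge^pE$ is $p$-regular.

The group in question is Serre dual to $H^{n+1-q}\big(P,(\wedge^pE)(d-t-n-2)\big)$. This vanishes because $n+1-q\ge1$ and $d-t-n-2\ge p-(n+1-q)$. The last assertion follows by base change, since $B$ is affine and therefore Stein.
\end{proof}

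\subsection{Hodge filtration and order of the pole}

The next lemma is a relative version of the theorem of \cite{DD90}. We prove it in \S\ref{poleproof}.

\begin{lem}\label{pole}
Let $\Y$ be a smooth quasi-projective variety and $\X$ a divisor with simple normal crossings. Let $\CG$ be an arbitrary effective divisor and $\CU=\Y\setminus\CG$. For $a\ge0$, let
\[
\CP^a=\big[\CK^a(\CG)\xrightarrow{\ d\ }\CK^{a+1}(2\CG)\xrightarrow{\ d\ }\CK^{a+2}(3\CG)\longrightarrow\cdots\big],
\]
with the first term in degree $a$. Then there is an injective linear map
\[
\tau:F^aH^i(\CU,\X;\BC)\longrightarrow\HH^i(\Y^{\mathrm{an}},\CP^a).
\]
For $\gamma\in F^aH^i(\Y,\X;\BC)$, the class $\tau(\gamma|_\CU)$ is the image of $\tau_0(\gamma)$ under the inclusion $\CK^{\ge a}\subset\CP^a$.
\end{lem}

\subsection{The connectivity theorem}

\begin{thm}\label{connectivity}
Let $\CS\subset\Y$ be the common zero set of finitely many nonzero sections $G_j\in H^0(\Y,\CO(s_j))$. Put $e=\sum s_j$ and $\CU=\Y\setminus\CS$. Then
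\[
H^i(\CU,\X)=0\qquad\text{if } i\le2n\text{ and } d>i+\big(\lceil i/2\rceil+1\big)e.
\]
\end{thm}

The single section $G=1$ gives $\CU=\Y$ and $e=0$, which is Nori's theorem.

\begin{proof}
Suppose first that there is one section, of degree $e$, and let $\CG$ be its divisor. Put $a=\lfloor i/2\rfloor$. The group $\HH^i(\Y^{\mathrm{an}},\CP^a)$ has a finite filtration whose graded pieces are subquotients of
\[
H^q\big(\Y^{\mathrm{an}},\CK^p((p-a+1)e)\big),\qquad p+q=i,\quad a\le p\le i.
\]
Here $q\le\lceil i/2\rceil\le n$ and $p-a+1\le\lceil i/2\rceil+1$. So all these groups vanish by Lemma \ref{vanishing}, and $F^aH^i(\CU,\X;\BC)=0$ by Lemma \ref{pole}.

We conclude with Nori's weight argument. By Hodge symmetry, every Hodge type $(u,v)$ occurring in $H^i(\CU,\X)$ has $u,v\le a-1$. All weights are therefore at most $2a-2\le i-2$. By \eqref{weights}, the group is zero.

In general, $\CU$ is covered by the open sets $\{G_j\ne0\}$. Each intersection of these sets is the complement of the divisor of one section of degree at most $e$. By the first case, its cohomology relative to $\X$ vanishes in all degrees up to $i$. The Mayer--Vietoris spectral sequence finishes the proof.
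\end{proof}

\subsection{Criterion for the support of a class}

In degree $2n+1$ the relative cohomology need not vanish. The same argument then tells us which hypersurfaces of low degree support a given class. The idea of reading off a support from an annihilator comes from the study of Noether--Lefschetz loci \cite{Voi89,Otw03}.

\begin{prop}\label{criterion}
Suppose that $d\ge2n+2+(n+2)s$. Let $G\in H^0(\Y,\CO(s))$ be nonzero and $\CU=\{G\ne0\}$. For $\gamma\in F^nH^{2n+1}(\Y,\X;\BC)$, we have $\gamma|_\CU=0$ if and only if $G\cdot\ol\delta\gamma=0$ in $H^{n+1}(\Y,\CK^n(s))$. The latter group is a projective $\CO(B)$-module of finite rank.
\end{prop}

\begin{proof}
By Lemma \ref{vanishing}, the fibers of $\CK^n(s)$ over $B$ have cohomology only in degree $n+1$. This gives the last assertion. In particular, the module embeds in its analytic counterpart.

The same lemma gives $H^q\big(\Y^{\mathrm{an}},\CK^p((p-n+1)s)\big)=0$ for $p+q=2n+1$ and $0\le q\le n$, since $p-n+1\le n+2$. Hence the projection
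\[
\HH^{2n+1}(\Y^{\mathrm{an}},\CP^n)\longrightarrow H^{n+1}(\Y^{\mathrm{an}},\CK^n(s))
\]
is injective. By Lemma \ref{pole}, its composition with $\tau$ is injective and sends $\gamma|_\CU$ to $G\cdot\ol\delta\gamma$.
\end{proof}

\subsection{Proof of Lemma \ref{pole}}\label{poleproof}

Let $l=\dim\Y$. Choose compactifications $\ol\Y$ and $\ol\CU$ as in \eqref{hodge}, with a morphism $\mu:\ol\CU\to\ol\Y$ that is an isomorphism over $\CU$. Put $\Y'=\mu^{-1}(\Y)$. Then $\Y'\to\Y$ is proper, and $D\cap\Y'=\mu^{-1}(\CG)$ as sets. We define $\tau$ by pushing forms forward as currents.

For $p\ge a$, put $k_p=p-a+1\ge1$. The wedge product identifies the Serre dual of the vector bundle $\CK^p(k_p\CG)$ with
\[
Q_p=\Omega_\Y^{l-p}(\log\X)(-k_p\CG),
\]
and the exterior derivative maps $Q_{p+1}$ to $Q_p$. Let $\mathcal D^{p,q}$ be the sheaf of $(0,q)$-currents on $\Y$ with values in $\CK^p(k_p\CG)$. Its sections are the continuous functionals on test forms, meaning smooth compactly supported $(0,l-q)$-forms with values in $Q_p$. The transposes of $\partial$ and $\ol\partial$, with the usual signs, make $(\mathcal D^{p,q})_{p\ge a}$ a double complex. By Stokes' theorem it contains $\CP^a$ as a subcomplex. By the Dolbeault lemma for currents it is a fine resolution of $\CP^a$.

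Now $\mu^{-1}(\X)\subset D\cup\ol\X$, and a local equation of $\CG$ pulls back to a function vanishing on $D$. So a section of any $Q_{p'}$ pulls back to a section of $\Omega^{l-p'}_{\Y'}(\log(D+\ol\X))(-D)$. Its product with a section of $\CL^p$ lies in
\begin{equation}\label{regular}
\Omega^{l-p'+p}_{\Y'}\big(\log(D+\ol\X)\big)(-D-\ol\X)\subset\Omega^{l-p'+p}_{\Y'}.
\end{equation}
Let $\alpha$ be a smooth $(0,q)$-form on $\ol\CU$ with values in $\CL^p$, where $p\ge a$. By \eqref{regular}, $\alpha\wedge\mu^*\phi$ is a smooth compactly supported form on $\Y'$ for every test form $\phi$, whatever its bidegree. We may therefore define a section $\mu_*\alpha$ of $\mathcal D^{p,q}$ by
\[
\langle\mu_*\alpha,\phi\rangle=\int_{\Y'}\alpha\wedge\mu^*\phi.
\]
Stokes' theorem, applied to the forms $\alpha\wedge\mu^*\phi$ of degree $2l-1$, shows that $\mu_*$ commutes with $\partial$ and $\ol\partial$. Passing to cohomology and using \eqref{hodge}, we obtain $\tau$.

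Over $\CU$ we have $\CP^a=\CK^{\ge a}$, and $\mu_*$ is the inclusion of forms into currents. So $\tau$ followed by the restriction to $\HH^i(\CU^{\mathrm{an}},\CK^\bullet)=H^i(\CU,\X;\BC)$ is the inclusion of $F^a$. Hence $\tau$ is injective.

Finally, let $\gamma\in F^aH^i(\Y,\X;\BC)$ be represented by a Dolbeault form $\alpha$ on $\ol\Y$ as in \eqref{hodge}. Then $\mu^*\alpha$ represents $\gamma|_\CU$. We have $\mu_*\mu^*\alpha=\alpha|_\Y$, because $\mu$ is an isomorphism outside sets of measure zero. This is the last assertion. \qed

\section{Cycles on $S\cap X$}

We now prove Theorems \ref{precise} and \ref{main}. Connectivity lifts the homology class of the spread of $z$ from $\CS\cap\X$ to $\CS$. Since $z$ has codimension at most one in $S\cap X$, the theory of divisors turns this into a statement about rational equivalence. A count of linear conditions then produces $S$ for every cycle of small degree.

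\subsection{From cohomology to cycles}

\begin{prop}\label{cycles}
Let $\iota:\X\hookrightarrow\Y$ be a closed embedding of smooth irreducible quasi-projective varieties. Let $\CS\subset\Y$ be closed of codimension at least $c-1$, and put $\CC=\CS\cap\X$ and $\CU=\Y\setminus\CS$. Suppose that
\begin{equation}\label{hyp}
H^i(\Y,\X)=H^i(\CU,\X)=0\qquad\text{for }i\le2c.
\end{equation}
\begin{enumerate}
\item We have $\codim_\X\CC\ge\min(c,\codim_\Y\CS)$.
\item Let $\Z$ be a cycle of codimension $c$ on $\X$, supported on $\CC$, with $\gamma(\Z)=0$. Then $\Z=\iota^!\CV$ in $\CH_*(\CC)$ for some cycle $\CV$ of codimension $c$ on $\Y$ supported on $\CS$.
\end{enumerate}
\end{prop}

Here $\iota^!$ is the refined Gysin map of \cite[Chapter 6]{Ful98}.

\begin{proof}
Cohomology with supports fits into exact sequences
\begin{gather*}
H^{i-1}(\CU,\X)\longrightarrow H^i_\CS(\Y,\X)\longrightarrow H^i(\Y,\X),\\
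H^i_\CS(\Y,\X)\longrightarrow H^i_\CS(\Y)\xrightarrow{\ \iota^*\ }H^i_\CC(\X)\longrightarrow H^{i+1}_\CS(\Y,\X).
\end{gather*}
By the first, $H^i_\CS(\Y,\X)$ vanishes for $i\le2c$ and embeds in $H^i(\Y,\X)$ for $i=2c+1$. By the second, $\iota^*$ is bijective for $i<2c$ and injective for $i=2c$. Moreover, $\gamma(\Z)=0$ implies that the class of $\Z$ in $H^{2c}_\CC(\X)$ is $\iota^*v$ for some $v\in H^{2c}_\CS(\Y)$.

Duality identifies $H^*_\CS(\Y)$ and $H^*_\CC(\X)$ with the Borel--Moore homology of $\CS$ and $\CC$. In each case the first nonzero group sits in degree twice the codimension. This proves (1). In particular $\dim\CC\le M+1$, where $M=\dim\X-c$.

Fix a projective compactification of $\Y$. Let $\nu:\wt\CS\to\ol\CS$ and $\lambda:\wt\CC\to\ol\CC$ be resolutions of the closures of the components of codimension $c-1$ in $\Y$ and in $\X$, respectively. Lemma \ref{divisors} applies to both.

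Since $\iota^*$ is an injective morphism of mixed Hodge structures in degree $2c$, the class $v$ is a Hodge class. By Lemma \ref{divisors}(2), it is the class of a cycle $\CV_0$ on $\CS$. The class $\Z-\iota^!\CV_0$ is then homologically trivial on $\CC$. By Lemma \ref{divisors}(3), it lies in $\lambda_*\Pic^0(\wt\CC)_\BQ$. It remains to show that
\begin{equation}\label{pic}
\lambda_*\Pic^0(\wt\CC)_\BQ\subset\iota^!\nu_*\Pic^0(\wt\CS)_\BQ.
\end{equation}

Write $\iota^![\nu^{-1}(\CS)]=\sum m_j[D_j]$, where the $D_j\subset\nu^{-1}(\CC)$ are subvarieties of dimension $M+1$. Let $f_j:\wt D_j\to\wt\CS$ be a resolution of the closure of $D_j$. Let $J$ be the set of $j$ with $\dim\nu(D_j)=M+1$. For $j\in J$, we choose $\wt D_j$ so that $\nu f_j=\lambda g_j$ for a morphism $g_j:\wt D_j\to\wt\CC$. The formula
\[
\varphi=\sum_{j\in J}m_j\,g_{j*}f_j^*
\]
defines a homomorphism of abelian varieties $\Pic^0(\wt\CS)\to\Pic^0(\wt\CC)$, and also the corresponding map $H^1(\wt\CS)\to H^1(\wt\CC)$. We claim that
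\begin{equation}\label{square}
\iota^!\nu_*=\lambda_*\varphi\ \text{ on }\Pic^0(\wt\CS),\qquad
\iota^*\nu_*=\lambda_*\varphi\ \text{ on }H^1(\wt\CS).
\end{equation}
Indeed, the Gysin map commutes with proper push-forward, with cap products and with the cycle map \cite[Theorem 6.2, Proposition 6.3, Theorem 19.2]{Ful98}. So in both cases the left side sends $\xi$ to $\sum_jm_j(\nu f_j)_*f_j^*\xi$. For $j\notin J$, the corresponding term comes from $\nu(D_j)$, which has dimension at most $M$. On such a variety $H^\BM_{2M+1}$ vanishes, and so does every homologically trivial $M$-cycle. These terms are therefore zero, which proves \eqref{square}.

In degree $2c-1$, the map $\iota^*$ is an isomorphism of mixed Hodge structures. It is thus an isomorphism on the parts of weight $2c-1$, and these are $H^1(\wt\CS)$ and $H^1(\wt\CC)$ by Lemma \ref{divisors}(1). The second identity in \eqref{square} now shows that $\varphi$ is an isogeny. The first then gives \eqref{pic}.
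\end{proof}

\subsection{Proof of Theorem \ref{precise}}

Take a spread $\X$, $\CS$, $\Z$ of $X$, of the equations of $S$ and of $z$, such that $\CS$ and $\CS\cap\X$ are flat over $B$. If $c=n$, choose it so that $\delta\Z=0$. Since $d>2c+(c+1)e$, Theorem \ref{connectivity} gives \eqref{hyp}.

We check that $\gamma(\Z)=0$. If $c<n$, then $H^{2c+1}(\Y,\X)=0$ by Theorem \ref{connectivity}, since $2c+1\le2n$ and $d>2c+1$. If $c=n$, the vanishing of $\delta\Z$ shows that the class of $\Z$ comes from $\HH^{2n}(\X,\Omega_\X^{\ge n+1})$. So $\gamma(\Z)$ comes from $\HH^{2n+1}(\Y,\CK^{\ge n+1})$. This group vanishes by Lemma \ref{vanishing}, since $d>2n+1$.

By Proposition \ref{cycles}, $\Z=\iota^!\CV$ in $\CH_*(\CS\cap\X)$. The refined Gysin map $o^!$ of the point $o\in B$ commutes with $\iota^!$ \cite[Theorem 6.4]{Ful98}, and $o^!\Z=z$ by flatness. Hence $V=o^!\CV$ satisfies $z=V\cdot X$ in $\CH_{n-c}(S\cap X)$. \qed

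By flatness, Proposition \ref{cycles}(1) also gives, under the same hypotheses on $S$,
\begin{equation}\label{proper}
\codim_X(S\cap X)\ge\min(c,\codim_PS).
\end{equation}

\subsection{Cycles of small degree}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $c=n-w\ge1$. The hypothesis on $z$ can be rewritten as
\[
\deg|z|\cdot\binom{s+w}{w}<\binom{s+w+3}{w+3}.
\]
By Lemma \ref{hull}, the forms of degree $s$ vanishing on $|z|$ have a base locus of dimension at most $w+2$, that is, of codimension at least $c-1$ in $P$. So $c-1$ general such forms cut out a set $S\supset|z|$ of codimension $c-1$. With $e=(c-1)s$, we have
\[
(c+1)(e+2)=2c+2+(c^2-1)s\le d
\]
by \eqref{sbound}.

If $w>0$, or if $w=0$ and $\delta z=0$, Theorem \ref{precise} gives $z=V\cdot X$ in $\CH_w(X)$. On $P$, the cycle $V$ is equivalent to a multiple of a linear space. So $z$ is equivalent to a multiple of a linear section. When $w=0$, this multiple is zero because $\deg z=0$. The converse in (1) holds because $\delta$ is defined on $\CH_0(X)$.
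\end{proof}

\begin{proof}[Proof of Corollary \ref{quadratic}]
A $1$-cycle of degree $0$ on $P$ is rationally trivial, so the condition is sufficient. Suppose conversely that $z$ is rationally trivial. By Lemma \ref{hull}, the forms of degree $s$ vanishing at the $m$ points have a base locus of dimension at most $1$. Let $C$ be the union of its one-dimensional components.

Then $n+1$ general such forms cut out a set $S$ which is the union of $C$ and finitely many points. By \eqref{sbound}, Theorem \ref{precise} applies with $c=n$ and $e=(n+1)s$. The set $S\cap X$ is finite by \eqref{proper}. So $z=V\cdot X$ as cycles, with $|V|\subset C$.

It remains to bound $k=\deg C$. The curve $C$ imposes at most $m$ conditions on forms of degree $s$. The same is then true of a general plane projection of $C$, which is a reduced curve of degree $k$. Such a plane curve imposes $\binom{s+2}{2}>m$ conditions if $k>s$, and $k(2s+3-k)/2\ge ks/2$ conditions if $k\le s$. Hence $k\le2m/s$.
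\end{proof}

\begin{rem}\label{optimal}
The relations between distinct points $p_1,\dots,p_m$ in $\CH_0(X)$ form a subspace of $\BQ^m$. For $m<\binom{s+2}{2}$, this subspace is determined by the intersection multiplicities with $X$ of the components of the curve $C$ above. So only finitely many subspaces occur.

This fails for $m=g+1$, where $g=\binom{d-1}{2}$ is the genus of a smooth plane section $C'$. For any nonzero integers $a_i$ with sum $0$, the map $(p_i)\mapsto\sum a_ip_i$ from $(C')^{m}$ to the Jacobian is onto. Torsion points are dense, so $\sum a_ip_i=0$ in $\CH_0(X)$ for some distinct $p_i$. By Theorem \ref{ML}, distinct points have distinct classes, so each space of relations is a proper subspace of $\{\sum a_i=0\}$. Hence infinitely many subspaces occur.
\end{rem}

\section{Subspaces of finite dimension in $\CH_0(X)$}

In this section we prove Theorem \ref{ML}. We use $\delta$ much as Buium uses the Manin map for abelian varieties over function fields \cite{Bui92}. By Proposition \ref{criterion}, having small support is a Zariski closed condition on a class, and it also defines a union of rational subspaces. The two facts together force finiteness.

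\begin{proof}[Proof of Theorem \ref{ML}]
Let $z_1,\dots,z_L$ be cycles with classes in $\Lambda$ whose supports are distinct sets of the kind described. Spread out all their points as sections, together with rational equivalences for a basis of the linear relations between the classes of the $z_j$. The classes $\gamma_j=\gamma(\Z_j)$ then span a subspace $H\subset H^{2n+1}(\Y,\X;\BQ)$ of dimension at most $r$, and $H_\BC\subset F^n$.

Let $K=\BC(B)$. For $\gamma\in H_\BC$, let $I(\gamma)$ be the kernel of the $K$-linear map
\begin{equation}\label{cat}
R_s\otimes_\BC K\longrightarrow H^{n+1}(\Y,\CK^n(s))\otimes_{\CO(B)}K,\qquad G\longmapsto G\cdot\ol\delta\gamma.
\end{equation}
We need two properties of $I(\gamma)$.

\smallskip
(a) \emph{For each $G\in R_s\otimes K$, the subspace $\{\gamma\in H_\BC: G\in I(\gamma)\}$ is defined over $\BQ$.} We may assume that $G\ne0$, and we may clear its denominators. By Proposition \ref{criterion}, the subspace is then the kernel of the restriction to $\{G\ne0\}$. This restriction is defined on rational cohomology.

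\smallskip
(b) \emph{$I(\gamma_j)$ consists of the forms vanishing at the $m$ points of the generic fiber of $|\Z_j|$.} Write $\Z_j=\sum a_i\sigma_i(B)$ with all $a_i\ne0$. By Bott's formula, $H^n(\Y,\Omega^n_\Y(s))=0$. So $\beta$ is injective after twisting by $\CO(s)$. By \eqref{compat} and \eqref{trace}, $G\in I(\gamma_j)$ if and only if
\begin{equation}\label{sum}
\sum a_i\,\sigma_i^*(G\omega)=0\qquad\text{for all }\omega\in H^0(\X_K,\Omega^N_\X(-s)).
\end{equation}
On the fibers of $\X\to B$,
\[
\Omega^N_\X(-s)\cong\wedge^n\big(T_\X(1)\big)\otimes\CO(d-2n-2-s).
\]
The first factor is globally generated, because $T_\X|_{\X_b}$ is a quotient of the $1$-regular bundle $E$ of \eqref{E}. The $m$ points impose independent conditions on the second factor, because $d-2n-2-s\ge s-1$. So the values of $\omega$ at these points can be prescribed freely. Each $\sigma_i^*$ is onto on $N$-forms. Hence \eqref{sum} holds exactly when $G$ vanishes at all $m$ points, which proves (b).

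\smallskip
A finite set that imposes independent conditions in degree $s-1$ has an $s$-regular ideal sheaf, so it is cut out by forms of degree $s$. By (b), the subspaces $I(\gamma_j)$ are therefore distinct, and each has codimension $m$. In particular $\gamma_j\ne0$.

Consider the set
\[
\Sigma=\{[\gamma]\in\PP(H_\BC):\codim I(\gamma)\le m\}.
\]
It is defined by the minors of size $m+1$ of \eqref{cat}. Expanding their coefficients in a basis of $K$ over $\BC$, we see that $\Sigma$ is cut out by complex forms of degree $m+1$. By B\'ezout's inequality it has at most $(m+1)^{r-1}$ irreducible components.

Let $T$ be a component. Since $H$ has only countably many subspaces, we can choose $[\gamma_T]\in T$ outside every rational subspace that does not contain $T$. By (a), $I(\gamma_T)\subset I(\gamma)$ for all $[\gamma]\in T$. If $[\gamma_j]\in T$, comparing codimensions gives $I(\gamma_j)=I(\gamma_T)$. So at most one index $j$ has $[\gamma_j]\in T$. As every $[\gamma_j]$ lies in $\Sigma$, we get $L\le(m+1)^{r-1}$.

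The last assertion of the theorem is the case $s=m=1$.
\end{proof}

\section{Complete intersections}\label{CI}

We finish with the setting of \cite{Nor93}. Let $Y\subset\PP^r$ be a smooth irreducible projective variety of dimension $n+k$, with $n,k\ge1$, defined over a countable algebraically closed field $k_0\subset\BC$.

\begin{thm}
There is an $\varepsilon>0$, depending only on $Y\subset\PP^r$ and $k$, with the following property. Let $X\subset Y$ be cut out by $k$ forms of degrees $d_1,\dots,d_k\ge d$ whose coefficients are algebraically independent over $k_0$. Let $z$ be a $w$-cycle on $X$ with $\deg|z|\le\varepsilon d^{k+2}$. If $w=0$, assume that the class of $z$ in $H^n(X,\Omega^n_{X/k_0})$ vanishes. Then the class of $z$ lies in the image of $\CH_{w+k}(Y)\to\CH_w(X)$.
\end{thm}

\begin{proof}
Spreading out over $k_0$ gives $\X=\X_1\cap\dots\cap\X_k\subset\Y=Y\times B$. Here $B$ is affine and smooth over the space of $k$-tuples of forms, and $\sum\X_j$ has simple normal crossings relative to $B$. For $\emptyset\ne I\subset\{1,\dots,k\}$, put
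\[
\X_I=\sum_{j\in I}\X_j,\qquad \CK_I^p=\Omega^p_\Y(\log\X_I)(-\X_I).
\]
Choose $\rho$ such that all the sheaves $\Omega_Y^j$ are $\rho$-regular on $\PP^r$. As in \eqref{E}, the restriction $E_I$ of $T_\Y(-\log\X_I)$ to a fiber is an extension of $T_Y$ by a sum of trivial bundles and of the bundles $M_{d_j}|_Y$, $j\in I$. So $\wedge^pE_I\otimes K_Y$ is $(\rho+p)$-regular. Serre duality gives, in both topologies,
\begin{equation}\label{vanCI}
H^q(\Y,\CK_I^p(t))=0\qquad\text{if } q<n+k\text{ and } d\ge\rho+p+t.
\end{equation}

Assume that
\begin{equation}\label{boundCI}
d\ge\rho+2n+k+(n+k)e.
\end{equation}
Let $\CU$ be the complement of the divisor of a section of degree at most $e$. Let $i\le2n$ and $a=\lfloor i/2\rfloor$. Lemma \ref{pole} and \eqref{vanCI} give
\[
F^aH^{i+|I|-1}(\CU,\X_I;\BC)=0\qquad\text{for all }I.
\]
For closed sets $A$ and $A'$ there is an exact sequence of mixed Hodge structures
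\[
H^i(\CU,A)\oplus H^i(\CU,A')\longrightarrow H^i(\CU,A\cap A')\longrightarrow H^{i+1}(\CU,A\cup A').
\]
Induction on the number of closed sets therefore yields $F^aH^i(\CU,\X;\BC)=0$. By \eqref{weights}, $H^i(\CU,\X)=0$. As in Theorem \ref{connectivity}, this extends to the complement of the zero set of several sections whose degrees add up to $e$. So \eqref{hyp} holds for all $c\le n$, and $\gamma(\Z)=0$ automatically when $c<n$.

For $c=n$, let $\CK^p=\ker(\Omega^p_\Y\to\Omega^p_\X)$. It is the sum of the sheaves $\CK^p_{\{j\}}$, whose intersections are the $\CK^p_I$. In local coordinates these are all monomial submodules of $\Omega^p_\Y$. Hence the complex
\[
\cdots\longrightarrow\bigoplus_{|I|=2}\CK_I^p\longrightarrow\bigoplus_{|I|=1}\CK_I^p\longrightarrow\CK^p\longrightarrow0
\]
is exact. By \eqref{vanCI}, $\HH^{2n+1}(\Y,\CK^{\ge n+1})=0$, so $\delta\Z=0$ again implies $\gamma(\Z)=0$. Proposition \ref{cycles} now gives the conclusion of Theorem \ref{precise} for every $S\subset Y$ of codimension at least $c-1$ that satisfies \eqref{boundCI}.

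Finally, let $c=n-w\ge1$ and $s=\lfloor(d-\rho-2n-k)/(n(n+k))\rfloor$. If $\varepsilon$ is small enough, then $1\le\deg|z|\le\varepsilon d^{k+2}$ implies that $s\ge1$ and
\[
\deg|z|\cdot\binom{s+w}{w}<\binom{s+w+k+2}{w+k+2}.
\]
By Lemma \ref{hull}, the forms of degree $s$ vanishing on $|z|$ have a base locus of dimension at most $w+k+1$. So $c-1$ general such forms cut out a set $S$ of codimension $c-1$ in $Y$, and $e=(c-1)s$ satisfies \eqref{boundCI}.
\end{proof}

\appendix

\section{Standard facts on Weil divisors and Hilbert functions}

We prove here two auxiliary statements used above. For the first, compare \cite[\S7]{Jan90}.

Let $T$ be a reduced quasi-projective scheme of dimension at most $M+1$, and let $\ol T$ be a projective closure. Let $\nu:\wt T\to\ol T$ be a resolution of the union of the components of dimension $M+1$, which may be empty. Restriction to $\nu^{-1}(T)$, followed by push-forward, defines maps
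\[
\nu_*:H^j(\wt T)\to H^\BM_{2M+2-j}(T),\qquad\nu_*:\Pic(\wt T)_\BQ\to\CH_M(T).
\]

\begin{lem}\label{divisors}
With this notation, the following hold.
\begin{enumerate}
\item $\nu_*$ maps $H^1(\wt T)$ isomorphically onto $W_{-2M-1}H^\BM_{2M+1}(T)$.
\item Every Hodge class of type $(-M,-M)$ in $H^\BM_{2M}(T)$ is the class of an $M$-cycle.
\item Every homologically trivial element of $\CH_M(T)$ lies in $\nu_*\Pic^0(\wt T)_\BQ$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an open set $T^\circ\subset T$ over which $\nu$ is an isomorphism and whose complement $T'$ has dimension at most $M$. Then $H^\BM_{2M}(T')$ is the group $Z_M(T')$ of $M$-cycles, and there is an exact sequence
\[
0\to H^\BM_{2M+1}(T)\to H^1(T^\circ)\xrightarrow{\ \partial\ }Z_M(T')\to H^\BM_{2M}(T)\to H^2(T^\circ).
\]
The image of $H^j(\wt T)\to H^j(T^\circ)$ is $W_jH^j(T^\circ)$ \cite[3.2.17]{Del}. This map is injective for $j=1$, which gives (1). For $j=2$, its kernel is spanned by the divisors contained in $\wt T\setminus T^\circ$.

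For (2), the restriction of a Hodge class $v$ to $T^\circ$ lifts to a Hodge class on $\wt T$, by semisimplicity of polarized Hodge structures. By the Lefschetz $(1,1)$-theorem, the lift is the class of a divisor $\xi$. Then $v-[\nu_*\xi]$ comes from $Z_M(T')$.

For (3), let $z$ be homologically trivial. By the description of the kernel above, $z|_{T^\circ}$ extends to a homologically trivial divisor on $\wt T$. Subtracting its image under $\nu_*$, we may assume that $z\in Z_M(T')$. Then $z=\partial\alpha$ for some $\alpha\in H^1(T^\circ)$. The boundary of $\alpha$ in $\wt T$ is a homologically trivial divisor $\xi$, and $\nu_*\xi=z$ because boundaries commute with open restriction and proper push-forward. Homologically trivial divisors on $\wt T$ lie in $\Pic^0(\wt T)_\BQ$, so (3) follows.
\end{proof}

\begin{lem}\label{hull}
Let $Z$ be a reduced closed subscheme of pure dimension $w$ in a projective space. If $\deg Z\cdot\binom{s+w}{w}<\binom{s+j}{j}$, then the base locus of the forms of degree $s$ vanishing on $Z$ has dimension less than $j$.
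\end{lem}

\begin{proof}
By Chardin's theorem \cite{Cha89}, the Hilbert function of $Z$ satisfies $h_Z(s)\le\deg Z\cdot\binom{s+w}{w}$. Suppose that the base locus contains a subvariety $T$ of dimension $j$. Then $h_T(s)\le h_Z(s)$. On the other hand, a general linear projection maps $T$ onto $\PP^j$, so $h_T(s)\ge\binom{s+j}{j}$. This is a contradiction.
\end{proof}

\end{document}
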